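\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\1}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cTF}{c_{\rm TF}}
\newcommand{\cD}{c_{\rm D}}
\newcommand{\Exc}{E_{\rm xc}}
\newcommand{\exc}{e_{\rm xc}}
\newcommand{\Rk}{R^{\rm k}}
\newcommand{\Rc}{R^{\rm c}}

\title[A uniform Local Density Approximation]{A Uniform Local Density Approximation for the Exchange-Correlation Energy}
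\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the grand-canonical exchange-correlation energy of a density $\rho$ differs from its Local Density Approximation by at most $\eps\int\rho^{4/3}+C\eps^{-10}\int|\nabla\rho|$. In contrast with the estimate of Lewin, Lieb and Seiringer, this error scales exactly like a Coulomb energy, and it is finite for every density of finite kinetic energy. The approximation is therefore valid whenever the reduced gradient is small on average, uniformly in the size of the density and in the strength of the interaction. The first power of the gradient cannot be lowered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the Kohn-Sham form of Density Functional Theory~\cite{KS}, the non-interacting kinetic energy and the classical electrostatic energy are computed exactly. Only the rest of the Levy-Lieb functional~\cite{Levy,Lieb}, the \emph{exchange-correlation energy} $\Exc(\rho)$, has to be modelled. The basic model is the \emph{Local Density Approximation} (LDA)
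\begin{equation}\label{eq:LDA}
\Exc(\rho)\approx\int_{\R^3}\exc\big(\rho(x)\big)\,dx,
\end{equation}
where $\exc(t)$ is the exchange-correlation energy per unit volume of the Uniform Electron Gas at density $t$. The right side is always of the order of $\int\rho^{4/3}$. One expects~\eqref{eq:LDA} to be accurate as soon as the \emph{reduced gradient} $|\nabla\rho|/\rho^{4/3}$ is small, whether the density is high or low.

The first rigorous justification is due to Lewin, Lieb and Seiringer~\cite{LLS}. For the grand-canonical Levy-Lieb energy minus the Hartree term, denoted by $E(\rho)$, they proved
\begin{equation}\label{eq:LLS}
\Big|E(\rho)-\int e_{\rm UEG}(\rho)\Big|\le\eps\int(\rho+\rho^2)+\frac{C(1+\eps)}{\eps}\int|\nabla\sqrt\rho|^2+\frac{C}{\eps^{4p-1}}\int|\nabla\rho^\theta|^p
\end{equation}
for $p>3$, $0<\theta<1$ and $2\le p\theta\le1+p/2$, and they obtained the same bound for the error in~\eqref{eq:LDA}. Csirik~\cite{Csi2} recently included non-collinear spins and lowered the power of $\eps$. For $\rho(N^{-1/3}x)$ with a regular enough profile, this reduces the error from $N^{11/12}$ to $N^{5/6}$.

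In these works $\Exc$ is estimated as the difference of two larger quantities. The error then contains kinetic terms, which dominate $\Exc$ at high density. Better powers of $\eps$ would not remove this difficulty. For instance, in the scaling $Z^2\rho(Z^{1/3}x)$ of heavy atoms, where~\eqref{eq:LDA} has been conjectured to become relatively exact~\cite{BCGP,Burke}, the term $\int|\nabla\sqrt\rho|^2$ is by itself as large as $\Exc$.

Here we estimate $\Exc$ directly and prove that
\begin{equation}\label{eq:intro}
\Big|\Exc(\rho)-\int_{\R^3}\exc(\rho)\Big|\le\eps\int_{\R^3}\rho^{4/3}+\frac{C}{\eps^{10}}\int_{\R^3}|\nabla\rho|
\end{equation}
for all $\eps>0$ and all densities for which the left side is defined. The two integrals on the right are those of the gradient-corrected Lieb-Oxford bound of Lewin and Lieb~\cite{LL}. Optimizing over $\eps$ gives
\[
\left|\frac{\Exc(\rho)}{\int\exc(\rho)}-1\right|\le C\left(\frac{\int|\nabla\rho|}{\int\rho^{4/3}}\right)^{1/11},
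\]
so the relative error is controlled by the mean reduced gradient alone. For $N\lambda^3\rho(\lambda x)$ it is $O(N^{-1/33})$, \emph{uniformly in} $\lambda>0$. This includes the regime $\lambda=N^{-1/3}$ of~\cite{LLS} and the atomic regime $\lambda=N^{1/3}$. The bound also covers densities in which dilute and dense regions coexist.

Section~\ref{sec:main} contains the definitions and the statements. In Section~\ref{sec:apriori} we derive general estimates on the Coulomb and kinetic energies, and in Section~\ref{sec:proof} we prove the theorems.

\section{Main result}\label{sec:main}

\subsection{The grand-canonical functionals}
Let $\gh=L^2(\R^3,\mathbb C^q)$, where $q$ is the number of spin states. A \emph{state} $\Gamma$ is a density matrix on the fermionic Fock space over $\gh$ which commutes with the particle number $\cN$ and has $\langle\cN\rangle<\infty$. We denote by $\gamma_\Gamma$ its one-particle density matrix, by $\rho_\Gamma$ its density and by $\rho^{(2)}_\Gamma$ its pair density, of total mass $\langle\cN(\cN-1)\rangle$. With $w(x)=|x|^{-1}$ we set
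\begin{gather*}
\cT(\Gamma)=\tr(-\Delta)\gamma_\Gamma,\qquad \cC(\Gamma)=\frac12\iint w(x-y)\rho^{(2)}_\Gamma(x,y)\,dx\,dy,\\
D(f)=\frac12\iint w(x-y)f(x)f(y)\,dx\,dy,\qquad \cW(\Gamma)=\cC(\Gamma)-D(\rho_\Gamma).
\end{gather*}
The densities of states with $\cT(\Gamma)<\infty$ are exactly the $\rho\ge0$ with $\sqrt\rho\in H^1(\R^3)$. For such a $\rho$ and for $\mu>0$, let
\[
E_\mu(\rho)=\inf_{\rho_\Gamma=\rho}\big\{\mu\cT(\Gamma)+\cW(\Gamma)\big\},\qquad T(\rho)=\min_{\rho_\Gamma=\rho}\cT(\Gamma),
\]
see~\cite{LLS,LLSrev}. The functionals of the introduction are $E=E_1$ and
\[
\boxed{\Exc(\rho)=E(\rho)-T(\rho).}
\]
The parameter $\mu$ keeps track of dilations, since
\begin{equation}\label{eq:scaling}
E\big(\mu^3\rho(\mu\,\cdot)\big)=\mu E_\mu(\rho).
\end{equation}

Every trace-class operator $0\le\gamma\le1$ is the one-particle density matrix of a quasi-free state~\cite{BLS}. For this state $\cW=-\cX(\gamma)$, with $\cX(\gamma)=\frac12\iint w(x-y)|\gamma(x,y)|^2\,dx\,dy$. On the other hand, all states satisfy the Lieb-Oxford inequality $\cW(\Gamma)\ge-C\int\rho_\Gamma^{4/3}$~\cite{LO}. Hence
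\begin{equation}\label{eq:apriori}
-C\int\rho^{4/3}\le E_\mu(\rho)-\mu T(\rho)\le0.
\end{equation}
Let $\cTF=\frac35(6\pi^2/q)^{2/3}$ and $\cD=\frac34(6/(\pi q))^{1/3}$ be the Thomas-Fermi and Dirac constants. By~\cite{Nam} and~\cite[Sec.~3]{LLS}, we have for $0<\eps\le1$
\begin{equation}\label{eq:T}
\Big|T(\rho)-\cTF\int\rho^{5/3}\Big|\le\eps\int\rho^{5/3}+\frac{C}{\eps^{13/3}}\int|\nabla\sqrt\rho|^2.
\end{equation}

\subsection{The Uniform Electron Gas}
We fix a radial function $\eta\ge0$ with $\int\eta=1$ and $\sqrt\eta\in C_c^\infty(B(0,1))$, and write $\eta_\delta=\delta^{-3}\eta(\cdot/\delta)$. Constants $C$ depend only on $q$ and on this choice. By~\cite[Thm.~1]{LLS}, the limit
\[
e_{\rm UEG}(t)=\lim_{L\to\infty}L^{-3}E\big(t\,\1_{[0,L]^3}*\eta_{\delta_L}\big)
\]
exists, and is the same for all $L^{-1}\ll\delta_L\ll L$. We define $\exc$ and $g$ by
\[
\exc(t)=e_{\rm UEG}(t)-\cTF t^{5/3}=t^{4/3}g(t^{1/3}).
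\]
With $\Xi_L=\1_{[0,L]^3}*\eta_{\sqrt L}$, it follows from~\eqref{eq:scaling} that
\begin{equation}\label{eq:thermo}
e_\mu(t):=\lim_{L\to\infty}L^{-3}E_\mu(t\,\Xi_L)=\mu\cTF t^{5/3}+t^{4/3}g(\mu t^{1/3}).
\end{equation}
By~\eqref{eq:T}, $g(\mu)$ is the limit of $L^{-3}(E_\mu-\mu T)(\Xi_L)$. It is thus concave in $\mu$, with values in $[-C,0]$. This implies $0\le g(\mu')-g(\mu)\le C(\mu'-\mu)/\mu$ for $\mu'\ge\mu$, and hence, uniformly in $\mu$,
\begin{equation}\label{eq:Lip}
\big|s^{4/3}g(\mu s^{1/3})-t^{4/3}g(\mu t^{1/3})\big|\le C\max(s,t)^{1/3}|s-t|.
\end{equation}
Using the free Fermi sea as a trial state gives $g\le-\cD$, see~\cite{LLS18,LLSrev}.

\subsection{The Local Density Approximation}

\begin{theorem}[Uniform Local Density Approximation]\label{thm:main}
There is a constant $C=C(q)$ such that
\begin{equation}\label{eq:main}
\boxed{\Big|\Exc(\rho)-\int_{\R^3}\exc\big(\rho(x)\big)\,dx\Big|\le\eps\int_{\R^3}\rho^{4/3}+\frac{C}{\eps^{10}}\int_{\R^3}|\nabla\rho|}
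\end{equation}
for every $\eps>0$ and every $\rho\ge0$ with $\sqrt\rho\in H^1(\R^3)$.
\end{theorem}

The right side is always finite, because $\int|\nabla\rho|\le2\|\sqrt\rho\|_2\|\nabla\sqrt\rho\|_2$. If kinetic errors are tolerated, the proof gives the following bound on the total energy.

\begin{theorem}[Levy-Lieb energy]\label{thm:total}
For the same densities and $0<\eps\le1$,
\begin{equation}\label{eq:total}
\Big|E(\rho)-\int e_{\rm UEG}(\rho)\Big|\le\eps\int\big(\rho^{4/3}+\rho^{5/3}\big)+\frac{C}{\eps^{7/3}}\int|\nabla\rho|+\frac{C}{\eps^{13/3}}\int|\nabla\sqrt\rho|^2.
\end{equation}
\end{theorem}

Since $\eps^{-7/3}|\nabla\rho|\le\eps\rho^{4/3}+C\eps^{-17/3}|\nabla\rho^{1/3}|^2$, this implies an inequality with the four error terms conjectured in~\cite[Sec.~2.3]{LLS}. For $\rho(N^{-1/3}x)$ it gives an error $O(N^{9/10})$ for every profile with $\sqrt\rho\in H^1$. For the regular profiles of~\cite{Csi2}, the rate $N^{5/6}$ proved there is better.

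\begin{remark}[Coupling constant]
By~\eqref{eq:scaling}, the estimate~\eqref{eq:main} holds with the same constant for $E_\mu(\rho)-\mu T(\rho)-\int\rho^{4/3}g(\mu\rho^{1/3})$, for every $\mu>0$. It is thus uniform along the whole adiabatic connection. Letting $\mu\to\infty$ and using Lemma~\ref{lem:high} below, we get the same bound on $E_{\rm x}(\rho)+\cD\int\rho^{4/3}$, where $E_{\rm x}=\lim_{\mu\to\infty}(E_\mu-\mu T)$ is the exchange functional.
\end{remark}

\begin{remark}[The power of the gradient is optimal]
Let $\Phi$ be non-decreasing, with $\Phi(0)=0$ and $\Phi(s)=o(s)$ at infinity, and let $\eps<\cD$. Then the last term of~\eqref{eq:main} cannot be replaced by any multiple of $\int\rho^{4/3}\Phi(|\nabla\rho|/\rho^{4/3})$. Indeed, for $\rho=m\1_{B(0,1)}*\eta_\delta$ this integral tends to zero with $\delta$, because $\Phi(s)\le\alpha s+C_\alpha\1(s>0)$ for every $\alpha>0$. Since $\Exc(\rho)\ge-D(\rho)\ge-Cm^2$ and $g\le-\cD$, we would obtain $(\cD-\eps)m^{4/3}\le Cm^2$, which is false for small $m$.
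\end{remark}

\begin{remark}[What is not proved]
The natural strongest form of~\eqref{eq:main} would have $C\int|\nabla\rho|$ alone on the right. We can neither prove nor disprove it, and the exponent $10$ is not expected to be optimal (see Remark~\ref{rmk:five}). As in~\cite{LLS}, our trial states do not have a fixed number of particles, so only the lower bound in~\eqref{eq:main} carries over to the canonical functionals.
\end{remark}

\section{A priori estimates}\label{sec:apriori}

\subsection{Localized states and the Pauli energy}
Let $A:\gh'\to\gh$ be a contraction and $\Gamma$ a state over $\gh'$. We denote by $\Gamma_{|A}$ the state with reduced density matrices $A^{\otimes k}\Gamma^{(k)}(A^*)^{\otimes k}$. It is obtained by lifting the isometry $u\mapsto Au\oplus\sqrt{1-A^*A}\,u$ to Fock space and taking a partial trace~\cite{Lewin}. Note that $(\Gamma_{|A})_{|A'}=\Gamma_{|A'A}$. When $K$ is the convolution with $\eta_\sigma$, Jensen's inequality and Newton's theorem give
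\begin{equation}\label{eq:Jensen}
\rho^{(2)}_{\Gamma_{|K}}\le(\eta_\sigma\otimes\eta_\sigma)*\rho^{(2)}_\Gamma,\qquad \cC(\Gamma_{|K})\le\cC(\Gamma),\qquad \cX(K\gamma K)\le\cX(\gamma).
\end{equation}

If $\cT(\Gamma)<\infty$, we write $\gamma_\Gamma=\sum_k|u_k\rangle\langle u_k|$ and regard $\bu=(u_k)_k$ as an $H^1$ function with values in a Hilbert space, so that $|\bu|^2=\rho_\Gamma$. The \emph{Pauli energy} and its density are
\[
\cP(\Gamma)=\int\tau_\Gamma=\cT(\Gamma)-\int|\nabla\sqrt{\rho_\Gamma}|^2,\qquad \tau_\Gamma=|\nabla\bu|^2-\big|\nabla|\bu|\big|^2\ge0.
\]
If $\bu=\sqrt\rho\,U$ with $|U|=1$, then $\tau_\Gamma=\rho|\nabla U|^2$. Multiplying $\bu$ by a real function $f$ multiplies $\tau_\Gamma$ by $f^2$, with no term in $\nabla f$.

\subsection{Lower bounds on the Coulomb energy}
Only the law of the positions matters in this subsection, so everything applies to general point processes. We use the Fefferman-de la Llave decomposition~\cite{FL} and its generalization by Hainzl and Seiringer~\cite{HS},
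\begin{equation}\label{eq:FL}
\frac{h(|x-y|)}{|x-y|}=\int_0^\infty\frac{\theta_h(2r)\,dr}{\pi r^5}\int_{\R^3}\1_{B(z,r)}(x)\1_{B(z,r)}(y)\,dz,
\end{equation}
where $\theta_h(s)=h-sh'+\frac12s^2h''-\frac18s^3h'''$. It holds for $h\equiv1$, and for $h\in W^{3,\infty}_{\rm loc}(0,\infty)$ vanishing at large distances, as is checked by differentiating three times. A ball $B$ of mass $m=\int_B\rho$ contributes
\begin{equation}\label{eq:omega}
\omega(B):=\iint_{B\times B}\big(\rho^{(2)}-\rho\otimes\rho\big)={\rm Var}(\cN_B)-m\ge-\min(m,m^2).
\end{equation}
The convex function equal to $m^2$ on $[0,1]$ and to $2m-1$ on $[1,\infty)$ lies between $\min(m,m^2)$ and $2\min(m,m^2)$. Hence $\omega(B)\ge-2\int_B\rho\min(1,|B|\rho)$ by Jensen's inequality. For every weight $\vartheta\ge0$ we deduce
\begin{equation}\label{eq:localLO}
\int_0^\infty\frac{\vartheta(r)\,dr}{r^5}\int\omega(B(z,r))\,dz\ge-C\int\rho(x)\int_0^\infty\vartheta(r)\min\big(1,r^3\rho(x)\big)\frac{dr}{r^2}\,dx.
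\end{equation}
For $\vartheta\equiv1$ this is a known route to the Lieb-Oxford inequality, see for instance~\cite{LNP}.

As in~\cite{GS,LLS}, we split the unit cube into $24$ congruent copies of a tetrahedron $\bD$, of diameter $1$, and repeat this pattern periodically. A \emph{random tiling of size $\ell$} is this tiling dilated by $\ell$, translated uniformly over a period and rotated uniformly. For its tiles $\bD_j$ we set $\xi_j=\1_{\bD_j}*\eta_\delta$, with $\xi_j=\1_{\bD_j}$ if $\delta=0$. We need a version of the Graf-Schenker inequality~\cite{GS} without the term $\int\rho^2$ that occurs in~\cite{LLS}.

\begin{lemma}[Graf-Schenker inequality]\label{lem:GS}
For $0\le\delta\le\ell$ and $\kappa=(1+C\delta/\ell)^{-1}$,
\[
\cW(\Gamma)\ge\kappa\,\bE\sum_j\cW\big(\Gamma_{|\sqrt{\xi_j}}\big)-\frac{C}{\ell}\int\big(\rho_\Gamma+\delta\rho_\Gamma^{4/3}\big).
\]
\end{lemma}

\begin{proof}
The expectation is the indirect energy for the potential $wh_\delta$, where $h_\delta(x-y)=\bE\sum_j\xi_j(x)\xi_j(y)$, so that $h_\delta=h_0*\eta_\delta*\eta_\delta$. A simplex meets each of its translates in a homothetic simplex. Hence $h_0$ is an average of functions $H(x)=(1-|x|/a)_+^3$ with $\ell/C\le a\le\ell$. For these, $\theta_H(s)=(1-s^3/(4a^3))\1(s<a)$.

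For $s\le4\delta$ we have $\theta_{h_\delta}(s)=1+O(\delta/\ell)$, because $h_\delta(0)=1+O(\delta/\ell)$ and $|\nabla^ih_\delta|\le C\delta^{1-i}/\ell$ for $i=1,2,3$. Let now $|x|=s>4\delta$ and $|y|\le2\delta$. Since $|\nabla^iH(z)|\le C|z|^{1-i}/\ell$,
\[
\nabla^iH(x-y)[x,\dots,x]=\nabla^iH(x-y)[x-y,\dots,x-y]+O(\delta/\ell).
\]
So $\theta_{h_\delta}(s)$ is an average of values $\theta_H(|x-y|)$, up to $O(\delta/\ell)$. In all cases
\[
0\le1-\kappa\,\theta_{h_\delta}(2r)\le C\big(\delta/\ell+\min(1,r^3/\ell^3)\big).
\]
We conclude by using this weight in~\eqref{eq:localLO}.
\end{proof}

\subsection{Two constructions of trial states}
The first construction merges states with overlapping supports. A related mixing of two states, with the same kind of interference term, appears in~\cite{QOT}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\Gamma_1,\dots,\Gamma_n$ be states and let $\sum_jA_jA_j^*\le1$. Let $\Gamma$ be the product state $\bigotimes_j\Gamma_j$ over $\gh\oplus\dots\oplus\gh$, localized by the contraction $(u_j)\mapsto\sum_jA_ju_j$. Then
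\[
\gamma_\Gamma=\sum_jA_j\gamma_{\Gamma_j}A_j^*,\qquad \cW(\Gamma)\le\sum_j\cW\big((\Gamma_j)_{|A_j}\big).
\]
\end{lemma}

\begin{proof}
Let $\gamma_j,\rho_j,\rho_j^{(2)}$ refer to $(\Gamma_j)_{|A_j}$. Each factor commutes with its own particle number. Expanding the two- and four-point functions therefore gives $\gamma_\Gamma=\sum_j\gamma_j$ and
\[
\rho_\Gamma^{(2)}-\rho_\Gamma\otimes\rho_\Gamma=\sum_j\big(\rho_j^{(2)}-\rho_j\otimes\rho_j\big)-\sum_{i\ne j}\tr_{\mathbb C^q}\gamma_i(x,y)\gamma_j(y,x).
\]
The last sum has a non-negative Coulomb energy by~\eqref{eq:FL}, since $\tr(\1_B\gamma_i\1_B\gamma_j)\ge0$.
\end{proof}

The second construction realizes a rough density with small occupation numbers.

\begin{lemma}[Wave packets of variable width]\label{lem:filler}
Let $0\le G\in L^1\cap L^{3/2}$ and $\eps>0$. There is a Lipschitz map $U$ from $\R^3$ to the unit sphere of $L^2(\R^3)$ such that the operator with kernel $\sqrt{G(x)G(y)}\,\langle U(y),U(x)\rangle$ is bounded by $\eps$, and
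\[
\int G|\nabla U|^2\le C\eps^{-1}\|G\|_{3/2}^2.
\]
\end{lemma}

\begin{proof}
The function $s(x)=\sup\{s\le s_0:\int_{B(x,2s)}G\le\eps\}$ is $\frac12$-Lipschitz and bounded away from zero. Take $U(x)=\sqrt{\eta_{s(x)}(x-\cdot)}$, so that $|\nabla U|\le C/s$. Since $|x-y|\le s(x)$ implies $|x-y|\le2s(y)$,
\[
\int G(x)|\langle U(x),\psi\rangle|^2dx\le\int G(x)\int_{B(x,s(x))}|\psi(y)|^2\,dy\,dx\le\eps\|\psi\|_2^2.
\]
This is the operator bound. Where $s<s_0$, we have $\eps=\int_{B(x,2s)}G\le C\min(s\|G\|_{3/2},s^3G^*(x))$, with $G^*$ the Hardy-Littlewood maximal function. Thus $s^{-2}\le s_0^{-2}+C\eps^{-1}(\|G\|_{3/2}G^*)^{1/2}$. We integrate against $G$, use the maximal inequality and take $s_0$ large.
\end{proof}

\subsection{The uniform gas at high density}
Let $P=n_F(-i\nabla)$, with $n_F=\1(|p|\le k_F)$, be the Fermi sea of density one. Its kinetic and exchange energies per unit volume are $\cTF$ and $\cD$. We write $\bar dp=q(2\pi)^{-3}dp$.

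Let $S$ be a bounded set and $0\le\gamma\le\1_S$ with $\tr\gamma\le2|S|$. As in~\cite{LY}, there is a function $0\le n\le1$ such that $\tr f(-i\nabla)\gamma=|S|\int fn\,\bar dp$. Set $\nu=\int|n-n_F|\,\bar dp$ and
\begin{equation}\label{eq:Sigma}
\Sigma=\int|p^2-k_F^2|\,|n-n_F|\,\bar dp=\frac{\tr(-\Delta)\gamma}{|S|}-\cTF+k_F^2\Big(1-\frac{\tr\gamma}{|S|}\Big).
\end{equation}
We have $\nu\le3$ and $\nu\le Cs+\Sigma/s$ for $0<s\le1$, hence $\nu\le C\sqrt\Sigma$. The Cauchy-Schwarz inequality, applied in the spin and in $y$ to $\gamma(y+z,y)$, gives
\begin{equation}\label{eq:X}
\cX(\gamma)\ge\frac{2\pi|S|}{q}\iint\frac{n(p)n(p')}{|p-p'|^2}\,\bar dp\,\bar dp'\ge|S|(\cD-C\nu)\ge|S|\big(\cD-C\sqrt\Sigma\big).
\end{equation}

That $g(\mu)\to-\cD$ as $\mu\to\infty$ follows from the correlation estimates of Bach~\cite{Bach} and of Graf and Solovej~\cite{GSo}, see~\cite{LLS18}. We give a short proof in the same spirit, with the rate that we need.

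\begin{lemma}\label{lem:high}
We have $-C\mu^{-5/16}\le g(\mu)+\cD\le0$.
\end{lemma}

\begin{proof}
Only the lower bound is at issue. Let $\Gamma$ be a state of finite energy with density $\Xi_L$, let $\gamma=\gamma_\Gamma$, and let $S$ be the cube of side $L+2\sqrt L$ supporting $\Xi_L$. For $B=B(z,r)$, let $Z$ be the second quantization of $P\1_BP^\perp$ and $Y=Z^*-Z$. Writing $Z=\sum_ka^*(Pe_k)a(P^\perp e_k)$ with an orthonormal basis of $\1_B\gh$, and using $\|a^*(f)\|=\|f\|$, we find
\[
y^2:=\langle Z^*Z\rangle\le|B|\tr(\1_BP^\perp\gamma P^\perp),\qquad \langle[Z,Z^*]\rangle\le c:=\tr(P\1_BP^\perp\1_BP\gamma).
\]
Hence $\langle Y^*Y\rangle\le(2y+\sqrt c)^2$. Expanding $\langle|\cN_B-\langle\cN_B\rangle-Y|^2\rangle\ge0$ gives ${\rm Var}(\cN_B)\ge\langle[\cN_B,Y]\rangle-\langle Y^*Y\rangle$, and so
\[
\omega(B)\ge\tr\big[(\1_BP+P\1_B-2\,\1_BP\1_B-\1_B)\gamma\big]-c-4y^2-4y\sqrt c.
\]

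We integrate over $z$. The operator $\int\1_BP\1_B\,dz$ is a Fourier multiplier $0\le\phi_r\le|B|$. The first two terms on the right produce the multiplier $-\phi_r$ inside the Fermi ball and $-2\phi_r-|B|$ outside. Let $x_r=\int n_F\phi_r\,\bar dp=\tr(\1_BP\1_BP)$ and
\[
v_r=|B|-x_r=\iint_{B\times B^c}|P(x,x')|^2\le Cr^2\log(1+r),
\]
where we used $|P(x,x')|\le C(1+|x-x'|)^{-2}$. Since $\int c\,dz\le|S|v_r$ and $\int y^2dz\le|S||B|^2\nu$, we obtain
\[
x_r+\frac1{|S|}\int\omega(B(z,r))\,dz\ge-C\big(r^3\nu+r^6\nu+r^3\sqrt{\nu v_r}\big).
\]
We use this for $\nu^{1/3}\le r\le\nu^{-1/4}$. For the other radii, the left side is at least $-\min(|B|^2,v_r)$ by~\eqref{eq:omega}. We now integrate against $dr/(2\pi r^5)$, which turns $x_r$ into $\cD$:
\[
|S|^{-1}\cW(\Gamma)+\cD\ge-C\nu^{1/2}(1+|\log\nu|)^{3/2}\ge-C\nu^{10/21}\ge-C\Sigma^{5/21}.
\]
By~\eqref{eq:Sigma}, $\cT(\Gamma)/|S|=\cTF+\Sigma+o(1)$ as $L\to\infty$. Therefore $g(\mu)+\cD\ge\inf_{\Sigma\ge0}(\mu\Sigma-C\Sigma^{5/21})\ge-C\mu^{-5/16}$.
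\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:total}}\label{sec:proof}

We first compute the energy of one tetrahedron on which $\rho$ has a small total variation (Sections~\ref{sec:local}--\ref{sec:upper}). We then cover most of $\int\rho^{4/3}$ by such tetrahedra, with sizes adapted to the density (Section~\ref{sec:cover}). In Section~\ref{sec:end} we compare the interacting and the non-interacting problems by modifying a state inside these tetrahedra only. The kinetic energy outside of them cancels exactly and is never estimated.

\subsection{The energy of one tetrahedron}\label{sec:local}
Let $\ell$ be larger than a suitable constant, let $\frac12\le\delta\le2$ and $\xi=\1_{\ell\bD}*\eta_\delta$. Let $B$ be the ball of radius $3\ell$ about the barycenter of $\ell\bD$. We consider a density $\rho$ with $\sqrt\rho\in H^1$ and
\begin{equation}\label{eq:hyp}
\frac1{|B|}\int_B\rho=1,\qquad V:=\int_B|\nabla\rho|\le\ell.
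\end{equation}
By the Sobolev-Poincar\'e and H\"older inequalities,
\begin{equation}\label{eq:Sob}
\|\rho-1\|_{L^{3/2}(B)}+\ell^{-1/2}\|\rho-1\|_{L^{6/5}(B)}+\ell^{-1}\|\rho-1\|_{L^1(B)}\le CV.
\end{equation}
The kinetic and Coulomb errors will be
\[
\Rk=\ell^2+\ell V^2,\qquad \Rc=\ell^2(1+V^{3/2}).
\]
They satisfy $\ell^{3/2}V\le\Rk\le\Rc$ and $\ell^2V\le\Rc$. We call a state $\Gamma$ \emph{admissible} if $\rho_\Gamma=\xi\rho$, $\cT(\Gamma)<\infty$ and $\Gamma=\Gamma'_{|\sqrt\xi}$ for some state $\Gamma'$.

\begin{proposition}\label{prop:local}
With infima over admissible states, we have for all $\mu>0$
\begin{gather}
\Big|\inf(\mu\cP+\cW)-\big(\mu\cTF+g(\mu)\big)|\ell\bD|\Big|\le C(\mu\Rk+\Rc),\label{eq:loc1}\\
\Big|\inf\cP-\cTF|\ell\bD|\Big|\le C\Rk.\label{eq:loc2}
\end{gather}
Moreover, for $\mu\ge1$ and every admissible $\Gamma$,
\begin{equation}\label{eq:loc3}
\mu\cP(\Gamma)+\cX(\gamma_\Gamma)\ge\big(\mu\cTF+\cD-C/\mu\big)|\ell\bD|-C\mu\Rk.
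\end{equation}
\end{proposition}

The bound~\eqref{eq:loc2} follows from~\eqref{eq:loc1} on dividing by $\mu$ and letting $\mu\to\infty$. Indeed, $\cW$ is bounded below, and it becomes non-positive when $\Gamma'$ is replaced by the quasi-free state with the same one-particle density matrix.

For the other bounds, $K$ denotes the convolution with $\eta_\sigma$, where
\begin{equation}\label{eq:sigma}
\sigma=\ell^{-3/2}\min(1,\sqrt\mu),\qquad\text{so that}\qquad \mu V/\sigma\le(1+\mu)\Rk.
\end{equation}

\subsection{Lower bounds in a tetrahedron}
Let $\Gamma$ be admissible. By the Lieb-Oxford inequality and~\eqref{eq:Sob}, we may assume that $\mu\cP(\Gamma)\le C(1+\mu)\ell^3$.

\subsubsection*{Step 1. Smoothing the state}
Let $b=\min(\sqrt2\,\rho,\sqrt\rho,\sqrt2)$. This is a bounded Lipschitz function of $\rho$, and $b^2=\rho$ where $\frac12\le\rho\le2$. Put $\varphi=b/\sqrt\rho\le1$ (with $\varphi=0$ where $\rho=0$) and $\tilde\Gamma=\Gamma_{|K\varphi}$. If $\bu$ represents $\gamma_\Gamma$, then $\gamma_{\tilde\Gamma}$ is represented by $\eta_\sigma*\bv$, where $\bv=\varphi\bu\in H^1$ has modulus $b\sqrt\xi\le\sqrt2$. From $|\nabla\bv|^2=\varphi^2\tau_\Gamma+|\nabla(b\sqrt\xi)|^2$ we get $|\nabla\bv|\le\alpha+\beta$, with $\alpha^2=\tau_\Gamma+2|\nabla\sqrt\xi|^2$ and $\beta=\sqrt\xi\,|\nabla b|$. Here
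\[
\int\alpha^2\le\cP(\Gamma)+C\ell^2,\qquad\int\beta\le CV.
\]

We use twice the elementary fact that $0\le d\le\min(M,a+a')$, with $a,a'\ge0$, implies $d^2\le a^2+2Ma'$. First, $|\nabla\eta_\sigma*\bv|\le\min(C/\sigma,\eta_\sigma*\alpha+\eta_\sigma*\beta)$ gives
\begin{equation}\label{eq:Ttilde}
\cT(\tilde\Gamma)\le\cP(\Gamma)+C\ell^2+CV/\sigma.
\end{equation}
Second, integrating $\nabla\bv$ along segments gives $\|\bv(\cdot+h)-\bv\|_2^2\le|h|^2\int\alpha^2+C|h|V$. The density of $\tilde\Gamma$ is $\tilde\rho=\eta_\sigma*(\xi b^2)-\lambda$, where
\[
\lambda(x)=\frac12\iint\eta_\sigma(y)\eta_\sigma(y')|\bv(x-y)-\bv(x-y')|^2\,dy\,dy'.
\]
By our choice of $\sigma$, we thus have $0\le\lambda\le2$ and $\int\lambda\le C$.

Next, $\cC(\tilde\Gamma)\le\cC(\Gamma)$ by~\eqref{eq:Jensen}. To compare the direct terms, note that a bounded function supported in $B$ has a potential of size at most $C\ell^2$, and that $0\le\rho-b^2\le C\min(|\rho-1|,|\rho-1|^{3/2})$. With~\eqref{eq:Sob} and $D(f)\le C\|f\|_{6/5}^2$, this gives
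\begin{gather*}
D(\xi\rho)-D(\xi b^2)\le C(\ell^2V^{3/2}+\ell V^2),\qquad D\big(\eta_\sigma*(\xi b^2)\big)-D(\tilde\rho)\le C\ell^2.
\end{gather*}
In Fourier space we also see that $D(\xi b^2)-D(\eta_\sigma*(\xi b^2))\le C\sigma^2\|\xi b^2\|_2^2\le C$. Hence
\begin{equation}\label{eq:Wtilde}
\cW(\tilde\Gamma)\le\cW(\Gamma)+C\Rc.
\end{equation}
Finally, by~\eqref{eq:Sob}, the mean density $t=|\ell\bD|^{-1}\int\tilde\rho$ satisfies
\begin{equation}\label{eq:mean}
|t-1|\le C\ell^{-3}(1+\ell V),\qquad\|\tilde\rho-t\,\eta_\sigma*\xi\|_{6/5}^2\le C(1+\ell V^2).
\end{equation}

\subsubsection*{Step 2. Comparison with the uniform gas}
As in~\cite{LLS}, we average a periodic state over translations. Place a copy of $\tilde\Gamma=(\Gamma'_{|\varphi})_{|K\sqrt\xi}$ on each tile of the tiling of size $\ell$. The densities add up to $t+G$, where $G$ is bounded, periodic and of mean zero. Let $\Phi$ be a periodic solution of $\Delta\Phi=G$. By Sobolev's inequality on the torus and~\eqref{eq:mean}, the integral of $|\nabla\Phi|^2$ over a period is at most $C\Rk$.

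We translate the tiling by $y$ and apply Lemma~\ref{lem:glue} with $A_j=\sqrt{\Xi_L}\,K\sqrt{\xi_j}$. The resulting state has density $\Xi_L(t+G(\cdot-y))$. Averaging over $y\in[0,\ell]^3$ produces the density $t\,\Xi_L$, and adds to $\cW$ the mean of $D(\Xi_LG(\cdot-y))$. We have
\[
\Xi_LG={\rm div}\big(\Xi_L\nabla\Phi-\Phi\nabla\Xi_L\big)+\Phi\Delta\Xi_L,
\]
together with $D({\rm div}F)\le2\pi\|F\|_2^2$ and $\|\nabla\Xi_L\|_2^2+\|\Delta\Xi_L\|_{6/5}^2=o(L^3)$. So the added term is at most $CL^3\ell^{-3}\Rk+o(L^3)$. Only $o(L^3)$ copies meet the set $\{0<\Xi_L<1\}$, and the energy of each of them is bounded above independently of $L$. By~\eqref{eq:thermo} we conclude that
\[
e_\mu(t)|\ell\bD|\le\mu\cT(\tilde\Gamma)+\cW(\tilde\Gamma)+C\Rk.
\]
Together with~\eqref{eq:Lip} and~\eqref{eq:sigma}--\eqref{eq:mean}, this proves the lower bound in~\eqref{eq:loc1}.

\subsubsection*{Step 3. The exchange energy}
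Let $\mu\ge1$ and let $S$ be the support of $\eta_\sigma*\xi$. Then $\gamma_{\tilde\Gamma}\le\1_S$, and both $|S|$ and $\tr\gamma_{\tilde\Gamma}$ equal $|\ell\bD|+O(\ell^2)$. By~\eqref{eq:Jensen}, \eqref{eq:Sigma} and~\eqref{eq:X},
\[
\mu\cT(\tilde\Gamma)+\cX(\gamma_\Gamma)\ge|S|\big(\mu\cTF+\cD+\mu\Sigma-C\sqrt\Sigma\big)-C\mu\ell^2.
\]
Since $\mu\Sigma-C\sqrt\Sigma\ge-C/\mu$, the bound~\eqref{eq:loc3} follows from~\eqref{eq:Ttilde}.

\subsection{Upper bound in a tetrahedron}\label{sec:upper}

\subsubsection*{Step 1. A homogeneous state}
Let now $t=1+2/\ell$. Let $\Gamma_L$ have density $t\,\Xi_L$ and energy within $1$ of $E_\mu(t\,\Xi_L)$. It is supported in a cube $S$ of side $L+2\sqrt L$. Put $T_L=\cT(\Gamma_L)/|S|$ and $W_L=\cW(\Gamma_L)/|S|$. For $L$ large, \eqref{eq:apriori}, \eqref{eq:thermo} and~\eqref{eq:Lip} give
\begin{equation}\label{eq:TLWL}
|W_L|\le C,\qquad\mu T_L\le C(1+\mu),\qquad\mu T_L+W_L\le e_\mu(1)+C(1+\mu)/\ell.
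\end{equation}

Tile space with copies of $S$, translated and rotated uniformly at random. Put independent copies of $\Gamma_L$ in the cubes that meet $B$, and call the averaged state $\Gamma^{\rm h}$. On $B\times B$, its one-particle density matrix agrees with a translation-invariant operator $\gamma^{\rm h}$, and its pair density is at most $t^2+k_0(x-y)$. Here $k_0\ge-t^2$ is the spherical average of
\[
z\mapsto\frac1{|S|}\int\big(\rho^{(2)}_{\Gamma_L}-\rho_{\Gamma_L}\otimes\rho_{\Gamma_L}\big)(y+z,y)\,dy.
\]
The operator $K\gamma^{\rm h}K$ has a constant density $t'$ and a constant kinetic energy density, which is at most $T_L$. Since $1+\sigma^2\Delta\le K^2\le1$, we have $0\le t-t'\le C\ell^{-3}$ for $L$ large.

Let $k=k_0*\eta_\sigma*\eta_\sigma$. This is the analogue of $k_0$ for the point process obtained by displacing the particles of $\Gamma_L$ independently, with law $\eta_\sigma$. We have $\frac12\int wk_0=W_L$ and, by Newton's theorem, $\frac12\int wk\le W_L+C\sigma^2$. We claim that, for $R\ge1$ and $\psi\in C_c^\infty$,
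\begin{equation}\label{eq:k}
\int_{|z|\le R}w\,(|k_0|+|k|)\le CR^2,\qquad\Big|\int\psi k\Big|\le C\|\Delta(1-\Delta)\psi\|_1.
\end{equation}
For the first bound, let $w_R$ be the part of~\eqref{eq:FL} with $h\equiv1$ and $r\le R$. Then $w_R\ge w/8$ on $B(0,R)$, and $\int w_R\le CR^2$. By~\eqref{eq:localLO}, $\int w_Rk\le\int wk+C\le C$. It remains to use $|k|\le k+2t^2$. The same argument applies to $k_0$.

For the second bound, note that $\int k(z)e^{-ip\cdot z}dz\ge-t$, because the variance of $\sum_je^{ip\cdot x_j}$ is non-negative. Moreover $\int(1-e^{-|z|})wk\le C$, and the Fourier transform of $(1-e^{-|z|})w$ is a positive multiple of the integrable function $|p|^{-2}(1+p^2)^{-1}$. Hence $\int|p|^{-2}(1+p^2)^{-1}|\hat k|\le C$, which implies the claim.

\subsubsection*{Step 2. The trial state}
Multiplication by $\sqrt\rho$ is not a contraction, so the peaks of $\rho$ need a separate treatment. Let $v=\chi(\rho-1)_+$, where $0\le\chi\le1$ is supported in $B$, equals $1$ on the support of $\xi$, and has $|\nabla\chi|\le C/\ell$. By~\eqref{eq:Sob}, $\|v\|_{3/2}+\|\nabla v\|_1\le CV$. Define
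\[
u=e^2\|\eta\|_\infty\,\sigma^{-3}e^{-|\cdot|/\sigma}*v,\qquad G_1=\frac{\rho\,\1(\xi>0)}{1+u},\qquad G_2=uG_1,\qquad F=\xi G_1.
\]
Then $|\nabla u|\le u/\sigma$, and $u(x)\ge\eta_\sigma*v(y)$ whenever $|x-y|\le\sigma$. Since $G_1\le(1+v)/(1+u)$, it follows that $\eta_\sigma*G_1\le1$. In particular $\|\sqrt{G_1}K\|\le1$. We also have $G_2\le u+v$ and $|F-\xi|\le\xi(|\rho-1|+u)$. Hence, for every cube $I$ of side $\sigma$,
\begin{equation}\label{eq:F}
\int_IF\le C\sigma^3,\qquad\|G_2\|_{3/2}+\|F-\xi\|_{3/2}\le CV.
\end{equation}

The operator $A_1=\sqrt{G_1/t'}\,K$ satisfies $\|A_1\|^2\le1/t'\le1-1/\ell$. Let $\gamma_2\le1/\ell$ be the operator of Lemma~\ref{lem:filler} for $G_2$, placed in one spin component, and let $U_2$ be the corresponding map. By Lemma~\ref{lem:glue} we glue $\Gamma^{\rm h}$, using $A_1$, with the quasi-free state of $\ell\gamma_2$, using $A_2=\ell^{-1/2}$. We then localize by $\sqrt\xi$, which amounts to gluing with $\sqrt\xi A_1$ and $\sqrt\xi A_2$. The resulting state $\Gamma$ has density $\xi(G_1+G_2)=\xi\rho$, and $\gamma_\Gamma$ is represented by
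\[
\sqrt{\xi\rho}\,\Big(\sqrt{\tfrac1{1+u}}\;U_1\oplus\sqrt{\tfrac u{1+u}}\;U_2\Big).
\]
Here $U_1$ represents $K\gamma^{\rm h}K/t'$, so that $|U_1|=1$ and $|\nabla U_1|^2\le T_L$. Thus $\Gamma$ is admissible and
\[
\tau_\Gamma\le FT_L+G_2|\nabla U_2|^2+\xi\rho\,\frac{|\nabla u|^2}{4u(1+u)^2}.
\]
The last term is absent if $u\equiv0$, and is otherwise at most $F|\nabla u|/\sigma$. By~\eqref{eq:F}, $\int F|\nabla u|\le C\|\nabla v\|_1$ and $\int F\le|\ell\bD|+C\ell V$. With Lemma~\ref{lem:filler}, \eqref{eq:sigma} and~\eqref{eq:TLWL}, we obtain
\begin{equation}\label{eq:Ptrial}
\mu\cP(\Gamma)\le\mu T_L|\ell\bD|+C(1+\mu)\Rk.
\end{equation}

\subsubsection*{Step 3. The Coulomb energy}
Let $Q(f,f')=\frac12\iint f(x)f'(y)(wk)(x-y)\,dx\,dy$. The quasi-free piece has $\cW\le0$. By Lemma~\ref{lem:glue} and~\eqref{eq:Jensen},
\[
t'^2\,\cW(\Gamma)\le Q(F,F)+(t^2-t'^2)D(F)\le Q(F,F)+C\ell^2.
\]
We write $F=\xi+f$ and estimate the three resulting terms.

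Since $k$ is radial, $Q(\xi,\xi)=\frac12|\ell\bD|\int wh_\delta k$. Lemma~\ref{lem:GS}, applied to the displaced point process, gives $Q(\xi,\xi)\le W_L|\ell\bD|+C\ell^2$.

For the cross term, fix a smooth function $\zeta$ equal to $0$ on $B(0,1)$ and to $1$ outside $B(0,2)$. Let $\psi(z)=\xi(x-z)\zeta(z)w(z)$. As $w$ is harmonic, $\Delta(1-\Delta)\psi$ vanishes unless $|z|\le2$ or $x-z$ is within distance $2$ of a face of $\ell\bD$. It is bounded by $C/(1+|z|)$, so its $L^1$ norm is at most $C\ell$. The two bounds in~\eqref{eq:k} then give $\|\xi*(wk)\|_\infty\le C\ell$. Hence $|Q(\xi,f)|\le C\ell\|f\|_1\le C\ell^2V$.

Finally we consider $Q(f,f)$. At distances larger than $4\sigma$ we have $w|k|\le2(w|k_0|)*\eta_\sigma*\eta_\sigma$. By~\eqref{eq:k}, these distances contribute at most $C\ell^2\|\eta_\sigma*|f|\|_2^2$. This is at most $C\ell^2V^{3/2}$, since $\eta_\sigma*|f|\le C$ and $\|f\|_{3/2}\le CV$. At distances smaller than $4\sigma$ we have $|k|\le C\sigma^{-3}\int_{B(0,6\sigma)}|k_0|\le C\sigma^{-2}$. By the Hardy-Littlewood-Sobolev inequality, these contribute at most $C\sigma^{-2}\sum_I\|f\|^2_{L^{6/5}(I)}$, where $I$ runs over a grid of cubes of side $\sigma$. On each cube, $\|f\|_1\le\min(C\sigma^3,\sigma\|f\|_{3/2})$, and so
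\[
\|f\|_{6/5}^2\le\|f\|_1\|f\|_{3/2}\le C\sigma^2\|f\|_{3/2}^{3/2}.
\]
The short distances thus contribute at most $CV^{3/2}$.

We have shown that $\cW(\Gamma)\le W_L|\ell\bD|+C\Rc$. With~\eqref{eq:Ptrial} and~\eqref{eq:TLWL}, this is the upper bound in~\eqref{eq:loc1}. Proposition~\ref{prop:local} is proved.\qed

\subsection{Tetrahedra adapted to the density}\label{sec:cover}
We return to a general density $\rho\not\equiv0$. Let $\ell$ be large, let $1\le V_0\le\ell/2$, and set
\[
\cR=\frac1\ell\int\rho^{4/3}+\frac{\ell^3}{V_0}\int|\nabla\rho|.
\]

\begin{proposition}\label{prop:cover}
There is a random finite family of smeared tetrahedra $\xi_j$ with $\sum_j\xi_j\le1$, and of numbers $\mu_j>0$, with the following properties.
\begin{itemize}
\item[(a)] Up to a rigid motion, $\xi_j(\cdot/\mu_j)$ and $\mu_j^{-3}\rho(\cdot/\mu_j)$ are as in Section~\ref{sec:local}, with a size $\ell_j\in[\ell/2,2\ell]$ and a variation $V_j\le V_0$. In the original variables, the corresponding balls $B_j$ have bounded overlap.
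\item[(b)] For every set $J$ of indices, $\chi_J=(1-\sum_{j\in J}\xi_j)^{1/2}$ satisfies
\[
\int\rho\Big(|\nabla\chi_J|^2+\sum_{j\in J}|\nabla\sqrt{\xi_j}|^2\Big)\le C\ell^2\sum_{j\in J}\mu_j^2.
\]
\item[(c)] $\bE\int\rho^{4/3}(1-\sum_j\xi_j)\le C\cR$.
\item[(d)] There is $\kappa\in(0,1]$ such that $\cW(\Gamma)\ge\kappa\,\bE\sum_j\cW(\Gamma_{|\sqrt{\xi_j}})-C\cR$ whenever $\rho_\Gamma=\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
We first cut space into cells of bounded mass, in the spirit of~\cite{LNP,Nam}. The cuts are random, so that Lemma~\ref{lem:GS} applies to each of them.

\emph{Step 1. A length scale.} The function $r(x)=\sup\{r\le r_0:\int_{B(x,r)}\rho\le\ell^6\}$ is $1$-Lipschitz and bounded away from zero. It satisfies $r^{-1}\le r_0^{-1}+C\ell^{-2}(\rho^*)^{1/3}$. For $r_0$ large, the maximal inequality gives
\begin{equation}\label{eq:r}
\int\frac\rho r\le\frac C{\ell^2}\int\rho^{4/3}.
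\end{equation}
Choose a maximal family of disjoint balls $B(x_i,r(x_i)/20)$ and put $O_i=B(x_i,r(x_i)/2)$. Since $r$ is $1$-Lipschitz, the $O_i$ have bounded overlap, and every set $A$ with ${\rm diam}\,A\le\inf_Ar/100$ lies in one of them. Let $m_i$ be the mean of $\rho$ on $O_i$, and let $\Theta=\sum_i\1_{O_i}|\rho-m_i|^{4/3}$. From $\int|f|^{4/3}\le\|f\|_1^{1/3}\|f\|_{3/2}$ and the Sobolev-Poincar\'e inequality we get
\begin{equation}\label{eq:Theta}
\int\Theta\le C\ell^2\int|\nabla\rho|\le C\cR.
\end{equation}

\emph{Step 2. Sharp cuts.} Take independent random tilings of sizes $s_k=2^{-k}r_0$, $k\ge0$, and start from the single cell $\R^3$. At stage $k$, intersect with the $k$-th tiling every current cell $A$ for which ${\rm diam}\,A>\inf_Ar/100$. A cell that is cut at stage $k\ge1$ has diameter at most $s_{k-1}$. Hence the cell containing $x$ can only be cut when $s_k\ge r(x)/202$, and the process ends after finitely many stages.

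Summing over these $k$, we see that the final cell $A(x)$ of $x$ satisfies
\begin{equation}\label{eq:dist}
\mathbb P\big({\rm dist}(x,\partial A(x))\le d\big)\le Cd/r(x).
\end{equation}
At each stage we also apply Lemma~\ref{lem:GS}, with $\delta=0$, to the states $\Gamma_{|\1_A}$ of the cells being cut. This gives
\begin{equation}\label{eq:sharp}
\cW(\Gamma)\ge\bE\sum_A\cW(\Gamma_{|\1_A})-C\int\frac\rho r,
\end{equation}
where the sum is over the final cells.

\emph{Step 3. Smooth cuts.} For a final cell $A$, let $m=m_i$, where $i$ is the first index such that $A\subset O_i$. Then $|\rho-m|^{4/3}\le\Theta$ on $A$. Cells with $m=0$ carry no mass and are ignored. For the others, take a new random tiling of size $\ell m^{-1/3}$, smeared at the scale $m^{-1/3}$. For a tile, let $B$ be the ball of radius $3\ell m^{-1/3}$ about its barycenter, and let $\mu^3$ be the mean of $\rho$ on $B$. We keep the tile if
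\[
B\subset A,\qquad\frac m2\le\mu^3\le2m,\qquad V:=\frac1\mu\int_B|\nabla\rho|\le V_0.
\]
The tiles kept in all the cells form our family. Property (a) holds by construction. The family is finite because each $B_j$ has mass at least $\ell^3$.

In the cell $A$, each of the functions $\xi_j$ and $\chi_J^2$ is a characteristic function convolved with $\eta_{m^{-1/3}}$. The gradients in (b) are therefore bounded by $Cm^{1/3}$, and supported within distance $m^{-1/3}$ of the faces of the tiles in $J$. By~\eqref{eq:Sob}, this layer has mass at most $C(\ell^2+\ell V_j)\le C\ell^2$ per tile. This proves (b).

For (c), consider first a rejected tile with $B\subset A$. We have $\int_B\rho^{4/3}\le C\int_B\Theta+Cm^{4/3}|B|$. If the second condition fails, then $m^{4/3}|B|\le C\int_B\Theta$ by Jensen's inequality. If only the third fails, then $m^{4/3}|B|\le C\ell^3V_0^{-1}\int_B|\nabla\rho|$. By bounded overlap and~\eqref{eq:Theta}, these tiles contribute at most $C\cR$. Next let $x\in A$ lie in the support of a tile with $B\not\subset A$. Either $\rho(x)>2m$, and then $\rho(x)^{4/3}\le C\Theta(x)$, or else ${\rm dist}(x,\partial A)\le C\ell\rho(x)^{-1/3}$. By~\eqref{eq:dist} and~\eqref{eq:r}, the expected contribution of such points is at most $C\int\Theta+C\ell\int\rho/r\le C\cR$.

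For (d), apply Lemma~\ref{lem:GS} to each term of~\eqref{eq:sharp}. The factor $\kappa=(1+C/\ell)^{-1}$ is the same in all cells, and the error in $A$ is
\[
\frac C\ell\int_A\big(m^{1/3}\rho+\rho^{4/3}\big)\le\frac C\ell\int_A\big(\rho^{4/3}+\Theta\big).
\]
The rejected tiles are controlled by the Lieb-Oxford inequality and (c).
\end{proof}

\subsection{End of the proof}\label{sec:end}
Fix a realization of the family and a threshold $\mu_0\in[1,\infty]$. Let $\Rk_j,\Rc_j$ be the errors of Section~\ref{sec:local} for the $j$-th tile, and put
\[
n_j=|\ell_j\bD|=\mu_j^3\int\xi_j,\qquad\mu_j'=\min(\mu_j,\mu_0),\qquad\mathcal E=\sum_j\mu_j\big(\mu_0^{-5/16}\ell^3+\mu_j'\Rk_j+\Rc_j\big).
\]
Under the dilation in (a), Pauli energies are divided by $\mu_j^2$ and Coulomb energies by $\mu_j$. For a state $\Gamma$ of density $\rho$ and finite kinetic energy, we define the local kinetic excess
\[
\pi_j(\Gamma)=\mu_j^{-2}\int\xi_j\tau_\Gamma-\cTF n_j.
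\]

Given admissible states $\Gamma_j$ on the tiles $j\in J$, we can glue them to $\Gamma$ by Lemma~\ref{lem:glue}, using the operators $\sqrt{\xi_j}$ and $\chi_J$. The new state $\Gamma^J$ has the same density $\rho$. The IMS formula for $\sqrt\rho$ and property (b) give
\begin{equation}\label{eq:surgery}
\begin{aligned}
\cT(\Gamma^J)&\le\cT(\Gamma)+\sum_{j\in J}\Big(\cP(\Gamma_j)-\int\xi_j\tau_\Gamma+C\mu_j^2\ell^2\Big),\\
\cW(\Gamma^J)&\le\cW(\Gamma_{|\chi_J})+\sum_{j\in J}\cW(\Gamma_j).
\end{aligned}
\end{equation}
We first take the $\Gamma_j$ almost optimal in~\eqref{eq:loc2}. Using $\cT(\Gamma^J)\ge T(\rho)$ and optimizing over $J$, we obtain
\begin{equation}\label{eq:excess}
\cT(\Gamma)-T(\rho)\ge\sum_j\mu_j^2\big(\pi_j(\Gamma)-C\Rk_j\big)_+.
\end{equation}

\subsubsection*{Step 1. Lower bound}
All the terms in~\eqref{eq:excess} are non-negative, so we may lower $\mu_j^2$ to $\mu_j\mu_j'$. This is what keeps the kinetic errors under control at high density. We then apply~\eqref{eq:loc1} with the parameter $\mu_j'$, and find
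\begin{align}
\cT(\Gamma)-T(\rho)+\sum_j\cW\big(\Gamma_{|\sqrt{\xi_j}}\big)&\ge\sum_j\mu_j\big(g(\mu_j')n_j-C\mu_j'\Rk_j-C\Rc_j\big)\notag\\
&\ge\sum_j\mu_jg(\mu_j)n_j-C\mathcal E.\label{eq:lower}
\end{align}
In the last line we used Lemma~\ref{lem:high} for the tiles with $\mu_j>\mu_0$.

\subsubsection*{Step 2. Upper bound}
Let $\Gamma$ be a quasi-free minimizer for $T(\rho)$, and let $\gamma=\gamma_\Gamma$. By~\eqref{eq:excess} and~\eqref{eq:loc2}, $|\pi_j(\Gamma)|\le C\Rk_j$ for every $j$. Hence, for the tiles with $\mu_j>\mu_0$, the bound~\eqref{eq:loc3} with the parameter $\mu_0$ and Lemma~\ref{lem:high} give
\[
-\cX\big(\sqrt{\xi_j}\,\gamma\sqrt{\xi_j}\big)\le\mu_j\big(g(\mu_j)n_j+C\mu_0^{-5/16}\ell^3+C\mu_0\Rk_j\big).
\]
On the remaining tiles, $J=\{j:\mu_j\le\mu_0\}$, we insert states $\Gamma_j$ that are almost optimal in~\eqref{eq:loc1} for the parameter $\mu_j$. Since $\chi_J^2\ge\sum_{j\notin J}\xi_j$, we have
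\[
\cW(\Gamma_{|\chi_J})=-\cX(\chi_J\gamma\chi_J)\le-\sum_{j\notin J}\cX\big(\sqrt{\xi_j}\,\gamma\sqrt{\xi_j}\big).
\]
Therefore~\eqref{eq:surgery} yields
\begin{equation}\label{eq:upper}
\Exc(\rho)\le\cT(\Gamma^J)+\cW(\Gamma^J)-\cT(\Gamma)\le\sum_j\mu_jg(\mu_j)n_j+C\mathcal E.
\end{equation}

\subsubsection*{Step 3. Choice of the parameters}
We have $\mu_jg(\mu_j)n_j=\exc(\mu_j^3)\int\xi_j$. By~\eqref{eq:Lip} and~\eqref{eq:Sob}, this differs from $\int\xi_j\exc(\rho)$ by at most $C\mu_j(\ell V_j+V_j^{3/2})\le C\mu_j\Rc_j$. We take expectations in~\eqref{eq:lower} and~\eqref{eq:upper} and use (c) and (d). The factor $\kappa$ is harmless, because $\cT(\Gamma)-T(\rho)\ge0$ and $\exc\le0$. The result is
\begin{equation}\label{eq:master}
\Big|\Exc(\rho)-\int\exc(\rho)\Big|\le C\cR+C\,\bE\,\mathcal E.
\end{equation}

By (a) and Jensen's inequality, $\sum_j\mu_j\ell^3\le C\int\rho^{4/3}$ and $\sum_j\mu_jV_j\le C\int|\nabla\rho|$. For finite $\mu_0$, the right side of~\eqref{eq:master} is therefore at most
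\begin{equation}\label{eq:param}
C\Big(\mu_0^{-5/16}+\frac{\mu_0}\ell\Big)\int\rho^{4/3}+C\Big(\mu_0\ell V_0+\ell^2V_0^{1/2}+\frac{\ell^3}{V_0}\Big)\int|\nabla\rho|.
\end{equation}
We choose
\[
\boxed{\mu_0=\eps^{-16/5},\qquad\ell=\eps^{-21/5},\qquad V_0=\eps^{-13/5}.}
\]
The two coefficients are then at most $C\eps$ and $C\eps^{-10}$. This proves~\eqref{eq:main} for small $\eps$. For large $\eps$ it follows from~\eqref{eq:apriori}, and the intermediate values only affect the constant. Theorem~\ref{thm:main} is proved.

For Theorem~\ref{thm:total} we take instead $\mu_0=\infty$, $\ell=C/\eps$ and $V_0=\ell^{2/3}$. We have $\mu_j^2\ell^3\le C\int_{B_j}\rho^{5/3}$ and
\[
\mu_j^2V_j^2=\Big(\int_{B_j}|\nabla\rho|\Big)^2\le C\ell^3\int_{B_j}|\nabla\sqrt\rho|^2.
\]
Hence the right side of~\eqref{eq:master} is at most
\[
\frac C\ell\int\big(\rho^{4/3}+\rho^{5/3}\big)+C\ell^{7/3}\int|\nabla\rho|+C\ell^4\int|\nabla\sqrt\rho|^2.
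\]
Adding~\eqref{eq:T} gives~\eqref{eq:total}.\qed

\begin{remark}\label{rmk:five}
Any improvement of Lemma~\ref{lem:high} improves Theorem~\ref{thm:main}. If $5/16$ can be replaced by $7/8$, then the choice $\mu_0=\eps^{-8/7}$, $\ell=\eps^{-15/7}$, $V_0=\ell^{2/3}$ in~\eqref{eq:param} gives $\eps^{-5}$ in place of $\eps^{-10}$. For $q=2$, the recent preprints~\cite{CMZ,Csi1}, on the Gell-Mann-Brueckner formula for Jellium and on the equality of Jellium with the uniform gas, together give $g(\mu)+\cD=O(\mu^{-1}\log\mu)$, which is enough for this. Our theorems do not rely on them.
\end{remark}

\end{document}
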